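\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The cubic nonlinear Schr\"odinger equation on the sphere for data in $H^{1/4}$ and below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cubic nonlinear Schr\"odinger equation on $S^2$ is locally well-posed, with Lipschitz flow, in the endpoint space $H^{1/4}$. We also go past this threshold. A priori estimates and existence of solutions hold in $H^s$ for every $s>1/5$, and the problem is well-posed in the Besov spaces $B^{1/4}_{2,q}$ for every $q<\infty$.
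\end{abstract}

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\kappa|u|^2u,\qquad u(0,x)=u_0(x),
\end{equation}
for a complex valued function $u(t,x)$, where $x$ lies on the unit sphere $S^2\subset\mathbb R^3$ and $\kappa=\pm1$. All results hold for both signs.

On $\mathbb R^2$ the problem is locally well-posed in $H^s$ for $s\ge0$, by T.~Cazenave and F.~Weissler \cite{cw}. On $\mathbb T^2$ the same is true for $s>0$, by J.~Bourgain \cite{bo}.

On $S^2$, N.~Burq, P.~G\'erard and N.~Tzvetkov proved local well-posedness for $s>1/4$ in \cite{bgt3}. They showed in \cite{bgt1} that uniform continuity of the flow fails for $0\le s<1/4$; see also V.~Banica \cite{ba}. At $s=1/4$, H.~Takaoka \cite{ta} obtained well-posedness in a modulation space $B^{1/4}$, which is much smaller than $H^{1/4}$. The recent accounts in \cite{dzz,qszz} still give $s>1/4$ as the known Sobolev range. Below $1/4$, solutions for random data were constructed by Burq, N.~Camps, C.~Sun and Tzvetkov \cite{bcst}. We know of no earlier existence theorem for arbitrary data in $H^s(S^2)$ with $s\le1/4$.

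\begin{notation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(S^2)$. We put $L^2_I=L^2(I\times S^2)$ and $\langle a\rangle=(1+a^2)^{1/2}$. The letter $\eps$ denotes an arbitrarily small positive number, on which implicit constants may depend.

Let $\mathcal H_k$ be the space of spherical harmonics of degree $k$, on which $-\Delta=\mu_k^2=k(k+1)$, and let $P_k$ be the projection onto it. The letters $A,K,L,M,N$ denote dyadic integers $1,2,4,\dots$. We set
$$
[K]=\{k:K\le k+1<2K\},\qquad f_K=\sum_{k\in[K]}P_kf,\qquad f_{\le K}=\sum_{L\le K}f_L,
$$
and define $f_{\ge K}$ likewise. The Besov and modulation norms are
$$
\|f\|_{B^s_{2,q}}=\big\|K^s\|f_K\|\big\|_{\ell^q_K},\qquad
\|f\|_{B^s}=\sum_k\langle\mu_k\rangle^s\|P_kf\|.
$$
Thus $B^s\subsetneq B^s_{2,1}\subsetneq H^s=B^s_{2,2}\subsetneq B^s_{2,q}$ for $q>2$.
\end{notation}

Our first theorem settles the endpoint. The space $X^{1/4,b}$ is defined in section 2.

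\begin{theorem}\label{thmA}
Let $r>0$. There is $T\sim(1+r)^{-64}$ such that, whenever $\|u_0\|_{H^{1/4}}\le r$, the problem \eqref{NLS} has exactly one solution
$$
u\in X^{1/4,b}([0,T])\subset C([0,T];H^{1/4}).
$$
The map $u_0\mapsto u$ is Lipschitz on this ball. If also $u_0\in H^s$ with $s>1/4$, then $u\in C([0,T];H^s)$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Together with \cite{bgt1,bgt3}, this shows that for $s\ge0$ the problem is uniformly well-posed in $H^s$ if and only if $s\ge1/4$.
\item[(ii)] The theorem covers all data of \cite{ta}, with a lifespan depending only on the weaker norm $H^{1/4}$. We do not discuss persistence of the $B^{1/4}$ norm. The proof applies to every cubic monomial in $u,\bar u$. For $u^3$, the $H^{1/4}$ result of \cite{ta} is restricted to the span of the functions $(x_1+ix_2)^k$.
\item[(iii)] The main step is the estimate, for $|I|\le1$,
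\begin{equation}\label{bil}
\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2_I}\lesssim|I|^{1/64}\|f\|\,\|g\|_{H^{1/4}}.
\end{equation}
We also obtain $\|e^{it\Delta}f\|_{L^4([0,1]\times S^2)}\lesssim\|f\|_{H^{1/8}}$. The corresponding estimates in \cite{bgt2,bgt3,hs} lose $\eps$ derivatives.
\end{itemize}
\end{remark}

The instability below $1/4$ does not prevent control of the norm.

\begin{theorem}\label{thmB}
Let $1/5<s\le1/4$ and $r>0$. There is $T=T(s,r)>0$ such that, whenever $\|u_0\|_{H^s}\le r$, the problem \eqref{NLS} has a distribution solution
$$
u\in C([0,T];H^s)\cap L^4([0,T]\times S^2),\qquad \sup_{0\le t\le T}\|u(t)\|_{H^s}\le C_sr.
$$
It is a limit of smooth solutions in both spaces. For smooth $u_0$ it is the smooth solution.
\end{theorem}

In particular, there is no norm inflation for $s>1/5$. We do not prove uniqueness for $s<1/4$, and we do not claim that $1/5$ is optimal. We do obtain uniqueness in a scale of spaces larger than $H^{1/4}$. The class $Y_T$ is defined in section 4.

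\begin{theorem}\label{thmC}
Let $1\le q\le\infty$ and $r>0$. There is $T>0$ such that, whenever $\|u_0\|_{B^{1/4}_{2,q}}\le r$, the problem \eqref{NLS} has exactly one solution $u\in Y_T$. It is bounded in $B^{1/4}_{2,q}$, and any two such solutions satisfy
\begin{equation}\label{holder}
\sup_{0\le t\le T}\|u(t)-v(t)\|\le C(r)\|u(0)-v(0)\|^{1/2}.
\end{equation}
If $q<\infty$, then $u_0\mapsto u$ is continuous from this ball into $C([0,T];B^{1/4}_{2,q})$.
\end{theorem}

For $q>2$ this map is not $C^3$ at the origin (Remark \ref{notC3}).

We now describe the method and its sources. The product of two harmonics is largest when they travel in the same or in opposite directions. We decompose products according to the distance from this configuration, by means of the Clebsch--Gordan decomposition. A microlocal angular decomposition was used for a similar purpose by X.~Huang and C.~D.~Sogge \cite{hs}. Y.~Deng, Y.~Zhang and Z.~Zhao \cite{dzz} used Clebsch--Gordan coefficients on $S^3$, and they also split a quadrilinear form into parts which are paired differently. We remove the loss in the divisor bound by such a splitting (Lemma \ref{quad}). It rests on classical facts about lattice points on short arcs of circles \cite{ja} and hyperbolas \cite{cj}.

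For Theorem \ref{thmB} we use time intervals depending on the frequency, following \cite{cct,kt,ikt}. The additional observation is that the largest interactions transfer almost no mass between frequencies. Theorem \ref{thmC} uses a variant of Yudovich's uniqueness argument \cite{yu}, on logarithmically short intervals like those of S.~Herr and B.~Kwak \cite{hk}.

Section 2 introduces the function spaces and the product formula. Section 3 contains the bilinear estimates, and section 4 the a priori estimates. The three theorems are proved in sections 5, 6 and 7.

\section{Function spaces and estimates for spherical harmonics}

We use the spaces of \cite{bo,bgt3}, rescaled to the time interval.

\begin{definition}
Let $0<\delta\le1/200$, $b=1/2+\delta$ and $b'=1/2-\delta$. Unless stated otherwise, $\delta=1/200$. For $I=[t_0,t_0+|I|]$ with $|I|\le1$, and a norm of the form $\|f\|_E^2=\sum_kw_k\|P_kf\|^2$, put
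$$
\|u\|_{X^b(I;E)}=\big\|\rho\mapsto(e^{-it\Delta}u(t))|_{t=t_0+\rho|I|}\big\|_{H^b((0,1);E)}.
$$
We write $X^{s,b}(I)$ if $E=H^s$, and $X^b(I)$ if $E=L^2$. The same notation is used with $b'$.
\end{definition}

Standard properties of Sobolev spaces on $(0,1)$ give the following bounds, with constants independent of $I$:
\begin{gather}
\sup_{t\in I}\|u(t)\|+\|u\|_{X^{b'}(I)}+\|u\|_{X^b(I')}\lesssim\|u\|_{X^b(I)}\quad(I'\subset I),\label{X1}\\
\|u\|_{X^b(I)}\lesssim\|u(t_0)\|+\sup_{\|\psi\|_{X^{b'}(I)}\le1}\Big|\int_I\langle(i\partial_t+\Delta)u,\psi\rangle\,dt\Big|.\label{X2}
\end{gather}
If $I$ is cut into $n$ equal intervals $I_j$, the Gagliardo form of the norm gives
\begin{equation}\label{X3}
\sum_j\|\psi\|_{X^{b'}(I_j)}\lesssim n\|\psi\|_{X^{b'}(I)}.
\end{equation}

In the following transfer principle, each factor may be restricted to a prescribed set of degrees.

\begin{lemma}\label{transfer}
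Suppose that for all intervals $I'\subset I$,
$$
\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2_{I'}}\le(|I'|/|I|)^{3\delta}\|f\|_{E_1}\|g\|_{E_2}.
$$
Then $\|uv\|_{L^2_I}\lesssim\|u\|_{X^{b'}(I;E_1)}\|v\|_{X^{b'}(I;E_2)}$.
\end{lemma}

\begin{proof}
Normalize both norms to be one. The Haar expansion of $e^{-it\Delta}u$ gives $u=\sum_{j\ge0}u^j$, where $u^j=e^{it\Delta}f_{j,n}$ on the $n$-th of the $2^j$ equal subintervals of $I$. The $j$-th Haar layer of a unit vector of $H^{b'}(0,1)$ has $L^2$ norm $O(2^{-jb'})$. Hence $\sum_n\|f_{j,n}\|_{E_1}^2\lesssim2^{2\delta j}$. Expand $v$ in the same way. Applying the hypothesis on each interval of the finer partition, we get
$$
\|u^iv^j\|_{L^2_I}\lesssim2^{-3\delta\max(i,j)+\delta(i+j)},
$$
which is summable.
\end{proof}

Call $(k,l,m)$ \emph{admissible} if $|k-l|\le m\le k+l$ and $k+l+m$ is even. For such a triple put
$$
d=d(k,l,m)=1+\min\{k+l-m,\ m-|k-l|\}.
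$$
The triple is \emph{regular} if $m\ge\max(k,l)/2$, and \emph{singular} otherwise.

By the Clebsch--Gordan theorem, $\mathcal H_k\otimes\mathcal H_l$ is the orthogonal sum of one copy of each $\mathcal H_m$ with $|k-l|\le m\le k+l$. Let $\Pi_m$ be the corresponding projections.

\begin{lemma}\label{gaunt}
The linear map $f\otimes g\mapsto P_m(fg)$ on $\mathcal H_k\otimes\mathcal H_l$ vanishes unless $(k,l,m)$ is admissible. In that case it sends a tensor $\Theta$ to a function of norm $\gamma^{1/2}\|\Pi_m\Theta\|$, where $\gamma=\gamma(k,l,m)$ is symmetric in $k,l$. For $l\le k$,
\begin{equation}\label{gamma}
\gamma\lesssim\langle l\rangle/d\quad\text{always},\qquad
\gamma\lesssim(\langle l\rangle/d)^{1/2}\quad\text{for regular triples}.
\end{equation}
\end{lemma}

\begin{proof}
The map commutes with rotations, so Schur's lemma gives the norm identity with some $\gamma\ge0$. Its squared Hilbert--Schmidt norm is then $(2m+1)\gamma$. The kernel of $P_k$ is $(2k+1)p_k(x\cdot y)/4\pi$, where $p_k$ is the Legendre polynomial. Computing the same norm with these kernels yields
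$$
\gamma=\frac{(2k+1)(2l+1)}{8\pi}\int_{-1}^1p_kp_lp_m.
$$
By Adams' formula \cite{ad}, the integral vanishes for inadmissible triples. Otherwise, with $2n=k+l+m$, it equals
$$
\frac2{2n+1}\,\frac{c_{n-k}c_{n-l}c_{n-m}}{c_n},\qquad c_j=4^{-j}\binom{2j}j\sim\langle j\rangle^{-1/2}.
$$
The numbers $k+l-m$ and $m-k+l$ have sum $2l$. Thus, for $l\le k$, we have $d\le l+1$ and
$$
\gamma\sim\Big(\frac{\langle l\rangle}d\Big)^{1/2}\Big(\frac{\langle k\rangle}{\langle m+k-l\rangle}\Big)^{1/2}.
$$
The last factor is bounded for regular triples. For singular triples, $l>k/2$ and $d=1+m-k+l\le1+m$, so it is $O((\langle l\rangle/d)^{1/2})$.
\end{proof}

We shall often use the following consequence, which we call the \emph{triangle rule}. The integral over $S^2$ of a product of four dyadic pieces vanishes unless the second largest frequency is at least a quarter of the largest.

The next lemma removes the singular triples from $L^4$ estimates.

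\begin{lemma}\label{six}
Every $f$ is a sum of six functions $h$, each satisfying $\|P_kh\|\le4\|P_kf\|$ for all $k$, and $P_m(P_kh\,P_lh)=0$ for all singular triples.
\end{lemma}

\begin{proof}
Let $\Omega_1,\Omega_2,\Omega_3$ be the self-adjoint generators of the rotations about the coordinate axes. On $\mathcal H_k$ each has spectrum $\{-k,\dots,k\}$, and $\sum_j\Omega_j^2=k(k+1)$. Let $E_j^\pm$ act on $\mathcal H_k$ as the spectral projection onto $\{\pm\Omega_j\ge k/2\}$, and put $S=\sum_{j,\pm}E_j^\pm$. Summing the inequalities $\Omega_j^2\le k^2/4+k^2(E_j^++E_j^-)$ gives $S\ge1/4$ for $k\ge1$, while $S=6$ on $\mathcal H_0$.

Take $h=E_j^\pm S^{-1}f$. Since $\Omega_j$ is a derivation, $P_kh\,P_lh$ is a sum of eigenfunctions of $\pm\Omega_j$ with eigenvalues at least $(k+l)/2$. It therefore has no component of smaller degree.
\end{proof}

\section{Bilinear estimates and counting of resonances}

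\begin{theorem}\label{free}
Let $U=e^{it\Delta}f$, $V=e^{it\Delta}g$ and $T=|I|\le1$. For $L\le K$,
\begin{align}
\|U_KV_L\|_{L^2_I}&\lesssim T^{1/16}L^{1/4}\|f_K\|\|g_L\|,\label{B1}\\
\|U_KV_L\|_{L^2_I}&\lesssim K^\eps(TL)^{1/4}\|f_K\|\|g_L\|\qquad\text{if }T\ge1/K.\label{B2}
\end{align}
Moreover, with $\theta=1/32$,
\begin{equation}\label{B3}
\|U_KV_{\le K}\|_{L^2_I}^2\lesssim\|f_K\|^2\sum_{L\le K}\Big(T+T^\theta\big(L^{-\theta}+(L/K)^\theta\big)\Big)L^{1/2}\|g_L\|^2.
\end{equation}
\end{theorem}

The proof needs two counting lemmas. The bound in the first does not depend on $K$.

\begin{lemma}\label{quad}
Let $\mathcal Q$ be the set of $x\in\mathbb Z^4$ with
$$
x_1^2+x_2^2=x_3^2+x_4^2\in[K^2,100K^2],\qquad|x_1+x_2-x_3-x_4|\le A.
$$
Then $\sum_{x\in\mathcal Q}\prod_{j=1}^4|\alpha_j(x_j)|\lesssim A^\eps\prod_{j=1}^4\|\alpha_j\|_{\ell^2}$.
\end{lemma}

\begin{proof}
Suppose that on a subset of $\mathcal Q$ the variables split into two pairs, each determining the other up to $n$ choices. By the Cauchy--Schwarz inequality, that subset contributes at most $n\prod\|\alpha_j\|_{\ell^2}$. For the pairs $(x_1,x_2)$ and $(x_3,x_4)$, the divisor bound gives $n\lesssim K^{\eps/100}$. So we may assume that $K$ is large and $A\le K^{1/100}$.

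{\it Contribution of $|x_1-x_3|\le K^{1/4}$ or $x_1^2=x_3^2$.}
We keep the same pairs. In the first case they are points at distance $O(K^{1/4})$ on a circle of radius $\rho\ge K$. A lattice triangle inscribed in this circle, with sides $a_1,a_2,a_3$, has area $a_1a_2a_3/4\rho\ge1/2$. Hence an arc of length $O(K^{1/4})$ contains at most two lattice points. In the second case $x_3=\pm x_1$ and $x_4=\pm x_2$. Thus $n=O(1)$.

{\it Contribution of the remaining quadruples.}
We use the pairs $(x_1,x_3)$ and $(x_2,x_4)$. Either one determines
$$
h=x_1^2-x_3^2=x_4^2-x_2^2,\qquad0<|h|\le100K^2.
$$
The numbers $x_1-x_3$ and $x_4-x_2$ divide $h$, differ by at most $A$, and have modulus at least $K^{1/4}/2$. Together with $h$, each of them determines its own pair. Ten choices would therefore give distinct divisors $n_1,\dots,n_{10}$ of $h$ with $|n_i|\ge K^{1/4}/2$ and $|n_i-n_j|\le2A$. Comparing prime powers, we would get
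$$
|h|\ge\operatorname{lcm}(n_1,\dots,n_{10})\ge\frac{\prod_i|n_i|}{\prod_{i<j}\gcd(n_i,n_j)}\ge2^{-55}K^{5/2-45/100}.
$$
This is impossible for large $K$, so $n\le9$.
\end{proof}

\begin{lemma}\label{count}
Let $L\le K$, $D\ge1$, $\tau\in\mathbb R$ and $m\ge0$. Let $\Sigma$ be the set of $(k,l)\in[K]\times[L]$ such that $(k,l,m)$ is admissible and $|\tau+\mu_k^2+\mu_l^2|\le D$. Then
\begin{gather}
\#\Sigma\lesssim K^\eps\min(D,K^2),\qquad\#\{(k,l)\in\Sigma:d<2A\}\lesssim AD^{1/2},\label{C1}\\
\sum_{\Sigma,\ \mathrm{regular}}\gamma\lesssim K^\eps\big((LD)^{1/2}+D(L/K)^{1/2}\big),\label{C2}\\
\min(1,D/K)\sum_\Sigma\gamma\lesssim K^\eps(L/K)^{1/2}\min(D,K^2).\label{C3}
\end{gather}
\end{lemma}

\begin{proof}
By symmetry we may assume $l\le k$. Put $x=k+l+1$ and $y=k-l$, so that $x^2+y^2=2(\mu_k^2+\mu_l^2)+1$. The point $(x,y)$ lies in a quarter annulus with radii $\sim K$, in which $x^2+y^2$ varies by at most $4D$. The divisor bound gives the first estimate.

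If $d<2A$, the point also lies in a fixed vertical or horizontal strip of width $2A$. The slices of the quarter annulus parallel to the strip have length $O(D^{1/2})$. This gives the second estimate in \eqref{C1}.

The length of a slice first increases and then decreases with its position. So the total length of the integer slices in the strip is bounded by a constant times the maximal length plus the area. A circle of radius $\sim K$ meets the strip in an angle $O((A/K)^{1/2})$, so the area is $O(D(A/K)^{1/2})$. Therefore
$$
\#\{(k,l)\in\Sigma:d<2A\}\lesssim\min\big\{K^\eps D,\ A+D^{1/2}+D(A/K)^{1/2}\big\}.
$$
The right side is $O(K^\eps(AD)^{1/2}+D(A/K)^{1/2})$. Multiplying by $(L/A)^{1/2}$ and summing over $A\le L$ proves \eqref{C2}.

Singular triples occur only if $L\sim K$. For them $d$ determines $y$, and then $x$ has $O(1+D/K)$ values. By \eqref{gamma} they contribute $O(K^\eps(K+D))$ to $\sum\gamma$. Together with \eqref{C2}, this gives \eqref{C3} for $D\le8K^2$. The choice $\tau=0$, $D=8K^2$ already includes all pairs, so \eqref{C3} holds for larger $D$ too.
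\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
For a set $\mathcal S$ of admissible triples and weights $w_l>0$, we have
\begin{equation}\label{basic}
\Big\|\sum_{\mathcal S}P_m(P_kU\,P_lV)\Big\|_{L^2_I}^2\lesssim T\Big(\sup_{m,\tau}\sum_{\substack{(k,l):(k,l,m)\in\mathcal S\\|\tau+\mu_k^2+\mu_l^2|\le1/T}}\frac\gamma{w_l}\Big)\|f\|^2\sum_lw_l\|P_lg\|^2.
\end{equation}
To see this, majorize $1_I$ by a nonnegative function with integral $O(T)$ and Fourier support in $[-1/T,1/T]$. Group the terms by $m$ and by the interval of length $1/T$ containing $\mu_k^2+\mu_l^2$. These groups are almost orthogonal. In each group apply Lemma \ref{gaunt} and the Cauchy--Schwarz inequality, and then use $\sum_m\Pi_m=1$.

{\it Proof of \eqref{B1} and \eqref{B2}.}
Let $R_{A,L}$ be the part of $U_KV_L$ coming from regular triples with $A\le d<2A$. By \eqref{basic}, \eqref{gamma} and \eqref{C1},
\begin{equation}\label{R1}
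\|R_{A,L}\|_{L^2_I}^2\lesssim(LAT)^{1/2}\|f_K\|^2\|g_L\|^2.
\end{equation}

For a second bound, divide the triples into three classes, in which $m$ is within $2A$ of $k+l$, $k-l$ or $l-k$ respectively. Fix a class and expand the squared norm over a time interval of length $2\pi$ containing $I$. Two pairs $(k,l)$ and $(k',l')$ interact only if
$$
\mu_k^2+\mu_l^2=\mu_{k'}^2+\mu_{l'}^2,\qquad|(k\pm l)-(k'\pm l')|\le4A,
$$
where the sign is fixed by the class. By Lemma \ref{gaunt} and the Cauchy--Schwarz inequality in $m$, their interaction is at most
$$
C(L/A)^{1/2}\|P_kf\|\|P_lg\|\|P_{k'}f\|\|P_{l'}g\|.
$$
Apply Lemma \ref{quad} with $\eps=1/6$ and $x=(2k+1,\pm(2l+1),2k'+1,\pm(2l'+1))$. It yields
\begin{equation}\label{R2}
\|R_{A,L}\|_{L^2_I}^2\lesssim L^{1/2}A^{-1/3}\|f_K\|^2\|g_L\|^2.
\end{equation}
The geometric mean of \eqref{R1} and \eqref{R2}, with weights $1/4$ and $3/4$, gives
\begin{equation}\label{R3}
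\|R_{A,L}\|_{L^2_I}\lesssim(T/A)^{1/16}L^{1/4}\|f_K\|\|g_L\|.
\end{equation}

Summing in $A$ proves \eqref{B1} for the regular part of the product. This part also satisfies \eqref{B2}, by \eqref{basic} and \eqref{C2} with $D=1/T\le K$. If $L\le K/4$, all triples are regular, and both estimates follow. By Lemma \ref{six}, the bounds for the regular part with $L=K$ also hold for $\|U_K\|_{L^4(I\times S^2)}^2$. H\"older's inequality then covers $L=K/2$ and $L=K$.

{\it Proof of \eqref{B3}.}
The terms with $L\ge K/2$ are covered by \eqref{B1}. The others add up to $\sum_{A,L}R_{A,L}$. By \eqref{R3}, the terms with $L\le1/T$ or $AL>K/8$ have total norm at most
$$
CT^{\theta}\|f_K\|\sum_{L\le K}\big(L^{-\theta}+(L/K)^\theta\big)L^{1/4}\|g_L\|.
$$
The square of this is bounded by the right side of \eqref{B3}, by the Cauchy--Schwarz inequality.

Now fix $A$, and treat all $L$ with $1/T<L\le K/(8A)$ together. We use \eqref{basic} with $w_l=\langle l\rangle^{1/2}$, so that $\gamma/w_l\lesssim A^{-1/2}$. We claim that the inner sum has $O(1)$ terms. Two of its pairs in the same class satisfy $|l-l'|\le|k-k'|+4A$. Hence
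$$
K|k-k'|\le|\mu_k^2-\mu_{k'}^2|\le\frac2T+(l+l'+1)|l-l'|\le2K+\frac K{2A}\big(|k-k'|+4A\big),
$$
and so $|k-k'|\le8$. For each $k$ there is at most one $l$, since $\mu_{l+1}^2-\mu_l^2=2(l+1)>2/T$. This proves the claim. The norm of this part is thus $O(T^{1/2}A^{-1/4}\|f_K\|\|g_{\le K}\|_{H^{1/4}})$, which is summable in $A$.
\end{proof}

To deduce \eqref{bil}, write
$$
UV=\sum_KU_KV_{\le K/4}+\sum_KV_KU_{\le K/4}+\sum_{K/2\le L\le2K}U_KV_L.
$$
In each of the first two sums the $K$-th term has degrees $\sim K$. These terms are almost orthogonal, and \eqref{B3} applies to them. For the third sum use \eqref{B1} and the Cauchy--Schwarz inequality. Likewise, \eqref{B1} and Schur's test give $\|U^2\|_{L^2_I}\lesssim\|f\|_{H^{1/8}}^2$.

\section{Nonlinear energy estimates on short time intervals}

The main estimate of this section controls the mass which moves to high frequencies.

\begin{theorem}\label{apriori}
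Let $1/5<s\le1/4$ and $s'<(7s-1)/2$. There is $\delta>0$ with the following property. If $u$ is a smooth solution on $[0,T]$, $T\le1$, and $\sup_t\|u(t)\|_{B^s_{2,\infty}}\le R$, then for all $N$,
\begin{equation}\label{tail}
\sup_{0\le t\le T}\|u_{\ge N}(t)\|^2\le\|u_{\ge N/4}(0)\|^2+C(R)T^\delta N^{-2s'}.
\end{equation}
\end{theorem}

We first bound the solution on intervals whose length depends on the frequency.

\begin{definition}
Let $1/5<\sigma\le1/4$ and $0<c\le1$. If $\sigma=1/4$, put
$$
T_K=c/\log_2(2K).
$$
If $\sigma<1/4$, choose $\eta>0$ with $\beta:=1-4\sigma+\eta<1/5$, take $\eps$ and $\delta$ small compared with $\eta$, and put
$$
T_K=cK^{-\beta}.
$$
For $T\le1$ define
$$
\|u\|_Y=\sup_K\ \sup_{I\subset[0,T],\ |I|\le T_K}K^\sigma\|u_K\|_{X^b(I)}.
$$
The class $Y_T$ consists of the functions for which this norm, with $\sigma=1/4$, is finite for some $c$.
\end{definition}

Implicit constants below do not depend on $c$ or $T$. Note that $T_K$ decreases, and that $T_N/T_K\lesssim(K/N)^{1/5}$ for $N\le K$.

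\begin{lemma}\label{short}
Let $I\subset[0,T]$ and $|I|\le T_K$. For $L\le M\le K$ and $K',K''\le K$,
\begin{align}
\|\psi_Lz_M\|_{L^2_I}&\lesssim c^{3\delta}(L/M)^{1/4}\|\psi_L\|_{X^{b'}(I)}\|z\|_Y,\label{S1}\\
\|\psi_Lz_{\le K'}\|_{L^2_I}&\lesssim c^{3\delta}\|\psi_L\|_{X^{b'}(I)}\|z\|_Y.\label{S2}
\end{align}
Moreover, with any of the factors conjugated,
\begin{multline}\label{S3}
\Big|\int_{I\times S^2}\psi_L\psi'_Mz_{\le K'}z'_{\le K''}\Big|\\
\lesssim c^{6\delta}(L/M)^{1/4}\|\psi_L\|_{X^{b'}(I)}\|\psi'_M\|_{X^{b'}(I)}\|z\|_Y\|z'\|_Y.
\end{multline}
\end{lemma}

\begin{proof}
In \eqref{S2} the frequencies of $z$ above $L$ can be summed by \eqref{S1}. So there we may assume $K'\le L$.

If $\sigma=1/4$, apply Lemma \ref{transfer} to \eqref{B1} and \eqref{B3}. The first gives \eqref{S1}. The second gives \eqref{S2}, because $|I|\log_2(2L)+|I|^\theta\lesssim c^\theta$.

If $\sigma<1/4$, let $I'\subset I$. Apply \eqref{B1} on $I'$, and apply \eqref{B2} on an interval of length $M^{-\beta}$ containing $I'$. The geometric mean with weights $48\delta$ and $1-48\delta$ gives
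$$
\|U_MV_L\|_{L^2_{I'}}\lesssim(M^\beta|I'|)^{3\delta}L^{1/4}M^{-\beta/4+\eps+12\delta}\|f_M\|\|g_L\|.
$$
The last power of $M$ is at most $M^{\sigma-1/4}$. By Lemma \ref{transfer},
$$
\|v_Mw_L\|_{L^2_I}\lesssim c^{3\delta}L^{1/4}M^{\sigma-1/4}\|v_M\|_{X^{b'}(I)}\|w_L\|_{X^{b'}(I)}.
$$
Taking $v=z$ proves \eqref{S1}. Taking $w=z$ and summing $(L/M)^{1/4-\sigma}$ over $L\le M$ proves \eqref{S2}.

If $L\ge M/4$, two applications of \eqref{S2} give \eqref{S3}. Otherwise, by the triangle rule, the part in which both $z$ and $z'$ have frequency below $M/4$ vanishes. In the rest, pair a dyadic piece of frequency at least $M/4$ with $\psi_L$ and use \eqref{S1}. Use \eqref{S2} for the other two factors, and sum the geometric series.
\end{proof}

Summing \eqref{S2} over intervals of length $T_K$, we obtain
\begin{equation}\label{L4}
\|u_K\|_{L^4([0,T]\times S^2)}^4\lesssim T_K^{-1}K^{-2\sigma}\|u\|_Y^4\lesssim c^{-1}K^{-1/5}\|u\|_Y^4.
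\end{equation}
Thus, if $\|u\|_Y<\infty$, then $u\in L^4$ and $|u|^2u=\sum_K\mathcal N^K(u)$ in $L^{4/3}$, where
$$
\mathcal N^K(u)=|u_{\le K}|^2u_{\le K}-|u_{\le K/2}|^2u_{\le K/2}.
$$
Up to conjugation, $\mathcal N^K(u)$ is a sum of three products $u_Ku_{\le K'}u_{\le K''}$ with $K',K''\le K$. Let $|I|\le T_N$ and $L\le N\le4K$. Cut $I$ into $O((K/N)^{1/5})$ equal intervals of length at most $T_{4K}$. By \eqref{S3} and \eqref{X3},
\begin{equation}\label{NK}
\Big|\int_I\langle\mathcal N^K(u),\psi_L\rangle\,dt\Big|\lesssim c^{6\delta}\Big(\frac KN\Big)^{1/5}\Big(\frac LK\Big)^{1/4}K^{-\sigma}\|u\|_Y^3\|\psi_L\|_{X^{b'}(I)}.
\end{equation}

\begin{lemma}\label{Ybound}
Let $u$ be a smooth solution on $[0,T]$ with $\sup_t\|u(t)\|_{B^\sigma_{2,\infty}}\le R$. If $c$ is small enough, depending on $R$, then $\|u\|_Y\lesssim R$.
\end{lemma}

\begin{proof}
Only $K\ge N/4$ contributes to the equation for $u_N$. Hence \eqref{X2} and \eqref{NK} with $L=N$ give $\|u\|_Y\lesssim R+c^{6\delta}\|u\|_Y^3$. This holds on every $[0,T']\subset[0,T]$. Since $u$ is smooth, its $Y$ norm is continuous in $T'$ and tends to $\|u(0)\|_{B^\sigma_{2,\infty}}$ as $T'\to0$. A continuity argument finishes the proof.
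\end{proof}

We also need a bilinear estimate with a symbol. Let $\mathcal F$ be the Fourier transform in time. For $a=a(k,l,m,\tau)$, define $\mathcal B_a(v,w)$ by
$$
\mathcal F[P_m\mathcal B_a(v,w)](\tau)=\sum_{k,l}a(k,l,m,\tau)\,\mathcal F[1_IP_m(P_kv\,P_lw)](\tau).
$$
We abbreviate $\lambda=\tau+\mu_k^2+\mu_l^2$.

\begin{lemma}\label{symbol}
Suppose that for all $m$, $\tau$ and $D\ge1$,
$$
\sum_{(k,l):\,|\lambda|\le D}|a|^2\gamma\le\Gamma\min(D,K^2),
$$
where $k$ and $l$ run over the degrees present in $v$ and $w$. Then
$$
\|\mathcal B_a(v,w)\|_{L^2(\mathbb R\times S^2)}\lesssim\Gamma^{1/2}(K^2|I|)^\delta\|v\|_{X^b(I)}\|w\|_{X^b(I)}.
$$
\end{lemma}

\begin{proof}
Put $\Theta=1_I\,(e^{-it\Delta}v)\otimes(e^{-it\Delta}w)$. The space $H^b(0,1)$ is stable under products, and extension by zero is bounded from it into $H^{b'}(\mathbb R)$. Hence
$$
\int|I|^{-1}\langle|I|\lambda\rangle^{2b'}\|\mathcal F\Theta(\lambda)\|^2\,d\lambda\lesssim\|v\|_{X^b(I)}^2\|w\|_{X^b(I)}^2.
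$$
By Lemma \ref{gaunt}, the $(k,l)$ term in the definition of $\mathcal B_a$ has norm
$$
|a|\gamma^{1/2}\|\Pi_m(P_k\otimes P_l)\mathcal F\Theta(\lambda)\|.
$$
Apply the Cauchy--Schwarz inequality in $(k,l)$, sum in $m$ and integrate in $\tau$. The lemma follows because
$$
\sum_{k,l}\frac{|I|\,|a|^2\gamma}{\langle|I|\lambda\rangle^{2b'}}\lesssim\Gamma\sum_{j\ge0}\frac{\min(2^j,K^2|I|)}{2^{j(1-2\delta)}}\lesssim\Gamma(K^2|I|)^{2\delta}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Choose $\sigma\in(1/5,s)$ and $\eta$ so that $1-7\sigma+2\eta\le-2s'$. Fix $c=c(R)$ as in Lemma \ref{Ybound}. In this proof constants may depend on $R$.

Let $\phi:\mathbb R\to[0,1]$ be even and Lipschitz, with $\phi=0$ on $|\xi|\le1/4$ and $\phi=1$ on $|\xi|\ge1/2$. Put $F(\xi)=\phi(\xi/N)$, $F_k=F(k+1/2)$ and $Fu=\sum_kF_kP_ku$. Then $\|u_{\ge N}\|^2\le\langle Fu,u\rangle\le\|u_{\ge N/4}\|^2$, and
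\begin{equation}\label{Flip}
|F(\xi)-F(\xi')|\lesssim\frac{|\xi-\xi'|}{\max(N,|\xi|)}.
\end{equation}
The equation gives
$$
\frac d{dt}\langle Fu,u\rangle=2\kappa\operatorname{Im}\langle u^2,uFu\rangle=\kappa\sum_{K,K'}\operatorname{Im}\langle\Phi^K,\Psi^{K'}\rangle,
$$
where
$$
\Phi^K=\sum_{\max(k,l)\in[K]}P_ku\,P_lu,\qquad\Psi^K=\sum_{\max(k,l)\in[K]}(F_k+F_l)P_ku\,P_lu.
$$
By \eqref{S2},
\begin{equation}\label{Phi}
\|\Phi^K\|_{L^2_I}+\|\Psi^K\|_{L^2_I}\lesssim K^{-\sigma}\qquad(|I|\le T_K).
\end{equation}

For $K'\le K$ and $|I|\le T_K$, set
$$
\Lambda=\operatorname{Im}\int_I\big(\langle\Phi^K,\Psi^{K'}\rangle+\langle\Phi^{K'},\Psi^K\rangle\big)\,dt.
$$
This vanishes unless $K\ge N/4$. In that case we claim
\begin{equation}\label{claim}
|\Lambda|\lesssim\omega N^{-\sigma}K^{-2\sigma},\qquad\omega:=K^\eps(K^2|I|)^\delta.
\end{equation}
For each $K$ there are $O(\log 2K)$ values of $K'$, and $O(K^\beta)$ intervals cover $[0,t]$. So \eqref{claim} bounds the increment of $\langle Fu,u\rangle$ by
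$$
CT^\delta N^{-\sigma}\sum_{K\ge N/4}K^{1-6\sigma+2\eta}\lesssim T^\delta N^{1-7\sigma+2\eta}.
$$
Here $1-6\sigma+2\eta<0$ because $\beta<1/5$. It remains to prove \eqref{claim}.

{\it Contribution of $K'>K/16$.}
Let $G$ be the multiplier in the degree $m$ and the time frequency $\tau$ with symbol
$$
G(m,\tau)=F\Big(\frac{m+\rho}2\Big)+F\Big(\frac{m-\rho}2\Big),\qquad\rho=\max(1-2\tau-m^2,0)^{1/2}.
$$
It is bounded and self-adjoint on $L^2(\mathbb R\times S^2)$. Therefore $\Lambda$ does not change if we replace $1_I\Psi^K$ by
$$
Z^K=1_I\Psi^K-G(1_I\Phi^K),
$$
and at the same time replace $1_I\Psi^{K'}$ by $Z^{K'}$. By \eqref{Phi}, it suffices to show that
\begin{equation}\label{Z}
\|Z^K\|_{L^2(\mathbb R\times S^2)}\lesssim\omega N^{-\sigma}K^{-\sigma}\qquad\text{for }K\gtrsim N.
\end{equation}
We have
$$
Z^K=\mathcal B_a(u_K,u_K)+2\sum_{L<K}\mathcal B_a(u_K,u_L),\qquad a=F_k+F_l-G(m,\tau).
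$$
Put $M=\max(N,L)$, so that $M\lesssim K$. For admissible triples with $(k,l)\in[K]\times[L]$ we claim the cancellation
\begin{equation}\label{null}
|a|^2\lesssim\frac dM+\min\Big(1,\frac{|\lambda|}K\Big).
\end{equation}

To prove it, assume $l\le k$. Let $x=k+1/2$ and $y=\pm(l+1/2)$, with the sign chosen so that $|x+y-m|\le d$. Since $(x+y)^2+(x-y)^2=1-2\tau+2\lambda$, we have
$$
|(x-y)^2-\rho^2|\lesssim|\lambda|+Kd.
$$
Both $|x-(m+\rho)/2|$ and $|y-(m-\rho)/2|$ are at most $h:=d+|x-y-\rho|$. As $F$ is even, \eqref{Flip} gives $|a|\lesssim\min(1,h/M)$. If $L\le K/4$, then $x-y\ge K/2$, so $h\lesssim d+|\lambda|/K$. If $L\ge K/2$, then $M\sim K$, and $x-y\ge0$ gives $h^2\lesssim|\lambda|+Kd$. In both cases \eqref{null} follows.

For the first term in \eqref{null} we use $\gamma d\lesssim L$ and \eqref{C1}. For the second we use \eqref{C3}. Thus Lemma \ref{symbol} applies with $\Gamma\lesssim K^\eps(L/M)^{1/2}$. Since $0<\sigma<1/4$,
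$$
\|Z^K\|_{L^2}\lesssim\omega K^{-\sigma}\sum_L\min(1,L/N)^{1/4}L^{-\sigma}\lesssim\omega K^{-\sigma}N^{-\sigma}.
$$
This is \eqref{Z}.

{\it Contribution of $K'\le K/16$.}
These interactions are not resonant. It is enough to bound $\int_I\langle v_Kw_L,\Xi\rangle\,dt$, where $v,w\in\{u,Fu\}$, $L\le K$ and $\Xi\in\{\Phi^{K'},\Psi^{K'}\}$. Only degrees $m<4K'$ occur in $\Xi$. So $L\ge K/2$, and the relevant triples in $v_Kw_L$ are singular, with $|k-l|<4K'$. We apply Plancherel's theorem to $1_Iv_Kw_L$ and $1_I\Xi$, and split at $|\tau|=K^2/4$.

On $|\tau|\le K^2/4$, the pairs in $v_Kw_L$ have $|\lambda|\ge K^2/2$. Cut the degrees of $v_K$ and $w_L$ into consecutive intervals of length $4K'$. Only equal or adjacent intervals interact. For two such intervals and fixed $m$, \eqref{gamma} gives $\sum\gamma\lesssim K'K\log K$. Apply Lemma \ref{symbol} with $a$ the indicator function of $\{m<4K',\ |\tau|\le K^2/4\}$ and $\Gamma\lesssim K^\eps K'/K$. Summing over the intervals by the Cauchy--Schwarz inequality, and using \eqref{Phi} for $\Xi$, we bound this part by
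$$
C\omega(K'/K)^{1/2}K^{-2\sigma}(K')^{-\sigma}\lesssim\omega K^{-3\sigma}.
$$

On $|\tau|>K^2/4$, the pairs in $\Xi$ have $|\lambda|\ge K^2/8$. By \eqref{C3}, the sum of $\gamma$ over $[K']\times[L']$, $L'\le K'$, is $O(K^\eps(K')^2(L'/K')^{1/2})$. So Lemma \ref{symbol} applies to this block with $\Gamma\lesssim K^\eps(K'/K)^2(L'/K')^{1/2}$. Also $\|v_Kw_L\|_{L^2_I}\lesssim K^{-\sigma}$ by \eqref{S1}. This part is therefore at most
$$
CK^{-\sigma}\,\omega\frac{K'}K(K')^{-\sigma}\sum_{L'\le K'}(L'/K')^{1/4}(L')^{-\sigma}\lesssim\omega K^{-3\sigma}.
$$
Since $K\ge N/4$, this proves \eqref{claim} and the theorem.
\end{proof}

For $\sigma=1/4$ the intervals are long enough to control differences.

\begin{theorem}\label{diff}
Let $\sigma=1/4$. Let $u,v$ be solutions on $[0,T]$ with $\|u\|_Y,\|v\|_Y\le R$. If $c$ is small depending on $R$, and $T/c$ is below an absolute constant, then
$$
\sup_{0\le t\le T}\|u(t)-v(t)\|\le C(R)\|u(0)-v(0)\|^{1/2}.
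$$
\end{theorem}

\begin{proof}
Put $w=u-v$. Fix $N$ and an interval $I=[t_0,t_1]$ with $|I|\le T_N$. We apply \eqref{X2} to $w_{\le N}$.

The difference $|u_{\le N}|^2u_{\le N}-|v_{\le N}|^2v_{\le N}$ is, up to conjugation, a sum of three products $w_{\le N}z_{\le N}z'_{\le N}$ with $z,z'\in\{u,v\}$. We estimate these by \eqref{S3} and Schur's test. The terms $\mathcal N^K(u)$ and $\mathcal N^K(v)$ with $K>N$ are summed by \eqref{NK}. We obtain
$$
\|w_{\le N}\|_{X^b(I)}\lesssim\|w_{\le N}(t_0)\|+c^{6\delta}R^2\|w_{\le N}\|_{X^b(I)}+R^3N^{-1/4}.
$$
For small $c$ the middle term is absorbed. Thus, with an absolute constant $C_1\ge2$,
$$
\sup_{t\in I}\|w_{\le N}(t)\|\le C_1\big(\|w_{\le N}(t_0)\|+R^3N^{-1/4}\big).
$$
We iterate this at most $1+(T/c)\log_2(2N)$ times, and add $\|w_{\ge2N}(t)\|\lesssim RN^{-1/4}$. If $T/c\le1/(8\log_2C_1)$, the result is
$$
\sup_{0\le t\le T}\|w(t)\|\le C(R)N^{1/8}\big(\|w(0)\|+N^{-1/4}\big).
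$$
Choose $N\sim1+\|w(0)\|^{-4}$, or let $N\to\infty$ if $w(0)=0$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}

All norms in this section are taken on $I=[0,T]$. By \eqref{bil} and Lemma \ref{transfer},
\begin{equation}\label{bilX}
\|uv\|_{L^2_I}\lesssim T^{1/64}\|u\|_{X^{b'}}\|v\|_{X^{1/4,b'}}.
\end{equation}
Decompose a product $u^1u^2u^3$ of three functions according to the factor of highest frequency. Up to permutation, the terms are $u^1_Ku^2_{\le K'}u^3_{\le K''}$ with $K',K''\in\{K/2,K\}$. Such a term is orthogonal to $\psi_N$ unless $N\le4K$. By \eqref{bilX}, its pairing with $\psi_N$ is at most
\begin{multline*}
\|u^1_Ku^2_{\le K'}\|_{L^2_I}\|\psi_Nu^3_{\le K''}\|_{L^2_I}\\
\lesssim T^{1/32}(N/K)^s\|u^1_K\|_{X^{s,b}}\|\psi_N\|_{X^{-s,b'}}\|u^2\|_{X^{1/4,b}}\|u^3\|_{X^{1/4,b}}.
\end{multline*}
Schur's test and \eqref{X2} now give, for $s\ge1/4$,
\begin{equation}\label{tri}
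\Big\|\int_0^te^{i(t-t')\Delta}(u^1u^2u^3)\,dt'\Big\|_{X^{s,b}}\lesssim T^{1/32}\sum_{j=1}^3\|u^j\|_{X^{s,b}}\prod_{i\ne j}\|u^i\|_{X^{1/4,b}}.
\end{equation}
The argument is unchanged if any factors on the left are conjugated.

Take $s=1/4$ and $T^{1/32}(1+r)^2$ small. By \eqref{tri}, the map
$$
u\mapsto e^{it\Delta}u_0-i\kappa\int_0^te^{i(t-t')\Delta}(|u|^2u)\,dt'
$$
is a contraction on a ball of radius $Cr$ in $X^{1/4,b}$. Its fixed point is a Lipschitz function of $u_0$.

By \eqref{X1}, the norm of a solution stays bounded on subintervals. Applying \eqref{tri} to the difference of two solutions on successive short intervals gives uniqueness in the whole space. For $s>1/4$, the estimate \eqref{tri} is linear in the higher norm. So $H^s$ regularity propagates on intervals whose length depends only on $s$ and $r$, and hence to $[0,T]$. \qed

\section{Proof of Theorem \ref{thmB}}

For use in section 7, we prove the a priori bound in $B^s_{2,q}$ for all $1\le q\le\infty$. Put $s'=1/5+3(s-1/5)$, so that $s<s'<(7s-1)/2$.

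Let $u_0$ be smooth with $\|u_0\|_{B^s_{2,q}}\le r$, and let $u$ be its maximal smooth solution. As long as $\sup_{[0,T]}\|u\|_{B^s_{2,q}}\le R$, Theorem \ref{apriori} gives
$$
\sup_{[0,T]}\|u\|_{B^s_{2,q}}\le C_0r+C(R)T^{\delta/2},
$$
where $C_0\ge1$ depends only on $s$. Take $R=3C_0r$, and choose $T=T(s,r)\le1$ so that the last term is at most $C_0r$. By continuity, $\|u(t)\|_{B^s_{2,q}}\le2C_0r$ for all $t\le T$ within the lifespan.

The lifespan exceeds $T$. Indeed, \eqref{tail} turns a bound in $B^s_{2,\infty}$ into a bound in $B^{s'}_{2,\infty}$ on the same interval, with a constant depending on the smooth datum. Each such step triples $s-1/5$. After finitely many steps the exponent exceeds $1/4$, and Theorem \ref{thmA} continues the solution.

Now let $u_0\in H^s$, and let $u^n$ be the smooth solution with datum $(u_0)_{\le2^n}$. These solutions exist on $[0,T]$ and obey the stated bound. By \eqref{tail},
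$$
\lim_{N\to\infty}\ \sup_n\ \sup_{0\le t\le T}\|u^n_{\ge N}(t)\|_{H^s}=0.
$$
By Lemma \ref{Ybound}, the norms $\|u^n\|_Y$ are bounded for a fixed $\sigma\in(1/5,s)$. Hence, for each $K$, the functions $u^n_K$ are uniformly H\"older continuous in time, with values in a finite dimensional space. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];H^s)$. By \eqref{L4} it also converges in $L^4([0,T]\times S^2)$. The cubic terms therefore converge in $L^{4/3}$, and the limit solves \eqref{NLS}. \qed

\section{Proof of Theorem \ref{thmC}}

Let $u^n$ again be the solution with datum $(u_0)_{\le2^n}$. By section 6 with $s=1/4$, these solutions are bounded by $Cr$ in $B^{1/4}_{2,q}$ on a common interval. By Lemma \ref{Ybound} with $\sigma=1/4$, we have $\|u^n\|_Y\lesssim r$ for small $c=c(r)$.

Decrease $c$ and $T$ so that Theorem \ref{diff} applies. Then $u^n$ is a Cauchy sequence in $C([0,T];L^2)$, and by \eqref{L4} also in $L^4$. Its limit $u$ is a solution. By lower semicontinuity it inherits the bounds in $Y$ and $B^{1/4}_{2,q}$, as well as \eqref{tail}. Theorem \ref{diff} then gives \eqref{holder}.

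Suppose that two solutions in $Y_T$ have the same datum. Decreasing $c$ does not increase their norms. So Theorem \ref{diff} applies on successive short intervals, and the solutions coincide.

Finally let $q<\infty$. By \eqref{tail} with $s'>1/4$, the quantity $\sup_t\|u_{\ge N}(t)\|_{B^{1/4}_{2,q}}$ tends to zero as $N\to\infty$, uniformly for data in a compact subset of the ball. The low frequencies are continuous in $t$, and by \eqref{holder} they depend continuously on the datum. This proves that $u\in C([0,T];B^{1/4}_{2,q})$ and that the flow is continuous. \qed

\begin{remark}\label{notC3}
Let $\varphi_k=(x_1+ix_2)^k$, so that $\|\varphi_k\|\sim k^{-1/4}$. The function $f=n^{-1/q}\sum_{j=1}^n\varphi_{4^j}$ has norm $\sim1$ in $B^{1/4}_{2,q}$. Put $U=e^{it\Delta}f$. A sum of two powers of $4$ determines its summands. Integrating in the longitude, we find for $j\le n$ that
$$
\langle e^{-it\Delta}(|U|^2U),\varphi_{4^j}\rangle=n^{-3/q}\Big(\|\varphi_{2\cdot4^j}\|^2+2\sum_{i\ne j}\|\varphi_{4^i+4^j}\|^2\Big)\gtrsim n^{-3/q}j\|\varphi_{4^j}\|^2.
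$$
The cubic term of the flow at time $t>0$ therefore has norm $\gtrsim t\,n^{1-2/q}$ in $B^{1/4}_{2,q}$. For $q>2$ this is unbounded in $n$, so the flow is not $C^3$ at the origin.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ad} J. C. Adams, On the expression of the product of any two Legendre's coefficients by means of a series of Legendre's coefficients, Proc. Roy. Soc. London 27 (1878).

\bibitem{ba} V. Banica, On the nonlinear Schr\"odinger dynamics on $S^2$, J. Math. Pures Appl. 83 (2004).

\bibitem{bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).

\bibitem{bcst} N. Burq, N. Camps, C. Sun and N. Tzvetkov, Probabilistic well-posedness for the nonlinear Schr\"odinger equation on the $2d$ sphere I: positive regularities, arXiv:2404.18229.

\bibitem{bgt1} N. Burq, P. G\'erard and N. Tzvetkov, An instability property of the nonlinear Schr\"odinger equation on $S^d$, Math. Res. Lett. 9 (2002).

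\bibitem{bgt2} N. Burq, P. G\'erard and N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, Amer. J. Math. 126 (2004).

\bibitem{bgt3} N. Burq, P. G\'erard and N. Tzvetkov, Bilinear eigenfunction estimates and the nonlinear Schr\"odinger equation on surfaces, Invent. Math. 159 (2005).

\bibitem{cw} T. Cazenave and F. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, Nonlinear Anal. 14 (1990).

\bibitem{cct} M. Christ, J. Colliander and T. Tao, A priori bounds and weak solutions for the nonlinear Schr\"odinger equation in Sobolev spaces of negative order, J. Funct. Anal. 254 (2008).

\bibitem{cj} J. Cilleruelo and J. Jim\'enez-Urroz, The hyperbola $xy=N$, J. Th\'eor. Nombres Bordeaux 12 (2000).

\bibitem{dzz} Y. Deng, Y. Zhang and Z. Zhao, Sharp bilinear eigenfunction estimate, anisotropic Strichartz estimate, and energy-critical NLS, arXiv:2509.09565.

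\bibitem{hk} S. Herr and B. Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$, Forum Math. Pi 12 (2024).

\bibitem{hs} X. Huang and C. D. Sogge, Strichartz estimates for the Schr\"odinger equation on Zoll manifolds, arXiv:2505.00884.

\bibitem{ikt} A. Ionescu, C. Kenig and D. Tataru, Global well-posedness of the KP-I initial-value problem in the energy space, Invent. Math. 173 (2008).

\bibitem{ja} V. Jarn\'{\i}k, \"Uber die Gitterpunkte auf konvexen Kurven, Math. Z. 24 (1926).

\bibitem{kt} H. Koch and D. Tataru, A priori bounds for the 1D cubic NLS in negative Sobolev spaces, Int. Math. Res. Not. (2007).

\bibitem{qszz} S. Qian, Y. Song, R. Zhang and J. Zheng, Generic ill-posedness for Schr\"odinger equation with power-type nonlinearity on $\mathbb S^2$, arXiv:2606.31215.

\bibitem{ta} H. Takaoka, Local well-posedness of the nonlinear Schr\"odinger equations on the sphere for data in modulation spaces, arXiv:1502.04283.

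\bibitem{yu} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
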